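\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cl}{\mathrm{cl}}

\title[Fourier series on compact Lie groups under arbitrary summation]{$L^p$ convergence of Fourier series on compact Lie groups under arbitrary summation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the exponents $p$ for which some ordering and grouping of the terms makes Fourier series on a non-abelian compact connected Lie group $G$ converge in $L^p$. For class functions the range is exactly $(\frac{2m}{m+1},\frac{2m}{m-1})$, where, for simple $G$, $m-1$ is the least dimension of a nonzero adjoint orbit. In this range the irreducible characters can be ordered into a Schauder basis. For general functions only $p=2$ is possible. More precisely, on a semisimple group every central idempotent multiplier of $L^p$, $p\neq2$, is a measure.

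\medskip
\noindent{\bf AMS Classification Numbers}: 43A50, 43A75, 43A22, 46B15
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a compact connected Lie group with its Haar probability measure. For $\lambda$ in the dual $\widehat G$, let $\chi_\lambda$ be the character and $d_\lambda$ the degree. A function $a$ on $\widehat G$ defines the central multiplier
\begin{equation}
\mathcal M_af=\sum_{\lambda\in\widehat G}a(\lambda)\,d_\lambda\,\chi_\lambda*f,
\end{equation}
initially on trigonometric polynomials, that is, on finite sums of matrix coefficients. If $a$ is the indicator of $\Sigma\subseteq\widehat G$, we write $S_\Sigma$ for $\mathcal M_a$. A \emph{summation method} is an increasing sequence of finite sets $\Sigma_j$ with union $\widehat G$. It \emph{converges} in a function space if $S_{\Sigma_j}f\to f$ in norm for every $f$ in that space. We consider $L^p(G)$ and its subspace $L^p_{\cl}(G)$ of class functions, always with $1\le p<\infty$.

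On a torus, cubes give a convergent method for all $1<p<\infty$. Semisimple groups behave differently. Polyhedral and spherical sums diverge in $L^p(G)$ for $p\ne2$ \cite{ST76,ST78,KST}. For class functions on $SU(2)$, the natural order converges exactly when $\frac32<p<3$ \cite{Pollard,NR}. In higher rank, Stanton \cite{Stanton} proved that polyhedral sums converge in $L^p_{\cl}(G)$ for $p$ in an interval around $2$. See \cite{GM,Amri,LR} for recent work on related expansions.

Since $\widehat G$ has no preferred order, one may ask what the best possible method can achieve. Giulini, Soardi, and Travaglini studied arbitrary methods in \cite{GST79,GST82}. Giulini \cite{Giulini} then showed that on a simple group of dimension $n$ and rank $l$, every method diverges in $L^p_{\cl}(G)$ when $p>\frac{2n}{n-l}$. As far as we know, this is still the best general obstruction, and the gap between it and Stanton's interval has not been closed in any rank $l\geq2$.

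Our starting point is the work of Huo and Wick \cite{HW} on the Bergman projection of the symmetrized polydisc. Building on \cite{CKY}, they pull the projection back through a ramified covering with Jacobian $J$, and so obtain an operator on anti-symmetric functions with the weight $|J|^{2-p}$. They show that anti-symmetry does not enlarge the range given by weights in one variable. The endpoint fails by a logarithm, which appears when all variables but one form a cluster and the last one runs through all scales. Class functions have the same structure, with the Weyl denominator as $J$. A cluster becomes a set of roots lying in a hyperplane, and the critical exponent is decided by the number of remaining roots.

Two obstacles arise in this setting. First, an arbitrary set $\Sigma$ has neither an explicit kernel nor a regular boundary, so the logarithm cannot be found by computing an example. Second, class functions cannot detect any divergence for $p$ near $2$. To treat $L^p(G)$ we need weights that are more singular than $|J|^{2-p}$.

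For a simple Lie algebra of compact type, let $m$ be one plus the least dimension of a nonzero adjoint orbit. For non-abelian $G$, let $m=m(G)$ be the largest of these numbers over the simple ideals of the Lie algebra $\mathfrak g$.

\begin{thm}\label{main}
Let $G$ be a non-abelian compact connected Lie group. The following are equivalent:
\begin{enumerate}
\item in some order, the irreducible characters form a Schauder basis of $L^p_{\cl}(G)$;
\item some summation method converges in $L^p_{\cl}(G)$;
\item $p\in(\frac{2m}{m+1},\frac{2m}{m-1})$.
\end{enumerate}
\end{thm}

For the simple types, $m$ takes the following values:
\[
\begin{array}{c|cccccccc}
&A_l&B_l,\,C_l&D_l\ (l\geq4)&G_2&F_4&E_6&E_7&E_8\\\hline
m&2l+1&4l-1&4l-3&11&31&33&55&115
\end{array}
\]
In every rank $l\ge2$ the critical exponent is strictly smaller than Giulini's. It is $\frac52$ instead of $\frac83$ for $SU(3)$, and $2+\frac1{57}$ instead of $2+\frac1{15}$ for $E_8$.

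On the whole of $L^p(G)$ we can list all the bounded operators $S_\Sigma$. A \emph{congruence class} in $\widehat G$ is the set of representations with a given central character.

\begin{thm}\label{main2}
Let $G$ be semisimple and $p\neq2$. Then $S_\Sigma$ is bounded on $L^p(G)$ if and only if it is convolution with a finite measure. For each $A<\infty$, only finitely many sets $\Sigma$ satisfy $\|S_\Sigma\|_{L^p(G)}\le A$. If $G$ is simple, then $S_\Sigma$ is bounded exactly when $\Sigma$ differs by a finite set from a union of congruence classes.
\end{thm}

The case $p=1$ of this description is the theorem of Ragozin \cite{Ragozin} and Rider \cite{Rider} on central idempotent measures. We know of no earlier classification for $p>1$. On the circle, by contrast, Littlewood--Paley theory gives uncountably many idempotent multipliers for each $1<p<\infty$. By averaging projections over $G\times G$, Theorem \ref{main2} also classifies the complemented bi-invariant subspaces of $L^p(G)$.

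\begin{co}\label{cor}
If $G$ is a non-abelian compact connected Lie group and $p\ne2$, then no summation method converges in $L^p(G)$.
\end{co}

Divergence for $p\neq2$ is sometimes quoted without a restriction on the method. The results known to us either concern special methods \cite{ST78,KST} or require $p$ to stay away from $2$ \cite{GST79,GST82,Giulini}.

The proofs have four steps.
\begin{enumerate}
\item Weyl's formulas turn $S_\Sigma$ into a multiplier on anti-symmetric functions on a maximal torus, with the weight $|J|^{2-p}$ (Section 2).
\item Half-spaces in the most singular directions give bounded multipliers, by Stanton's method. Using order statistics, we order $\widehat G$ so that each initial segment is built from boundedly many such half-spaces (Theorem \ref{thmA}).
\item We discard the factors of $J$ that belong to a cluster. The remaining factors force fractional smoothness on the indicator of $\Sigma$, and at the endpoint this fails by a logarithm for every large finite set (Theorem \ref{thmB}).
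\item For general functions, we replace the conjugates of the torus by other families of translates of a subgroup. This yields new weights, including those attached to Besicovitch sets (Theorem \ref{thmC}).
\end{enumerate}
The smoothness obstruction in (3) is a discrete form of the fact that integer-valued functions in $W^{1/p,p}$ are constant \cite{BBM}. The combination of a square function with a Besicovitch set in (4) comes from Fefferman's theorem on the ball multiplier and the lemma of Y. Meyer used there \cite{Fefferman}.

Section 2 reduces the results above to three estimates, which are proved in Sections 3, 4, and 5. Section 6 contains an example and some questions.

The notation $X\lesssim Y$ means $X\le CY$ with $C$ independent of $\Sigma$, of the functions involved, and of the scale parameters. For an operator, $\|\cdot\|_{X}$ denotes its norm on the space $X$.

\section{Pull back from $G$ to a maximal torus}
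\subsection{From $G$ to $T$}
Fix an $\Ad$-invariant inner product on $\mathfrak g$ and a maximal torus $T$ of dimension $l$, with Lie algebra $\mathfrak t$ and Weyl group $W$. The characters of $T$ are $e^\mu(\exp x)=e^{i\langle\mu,x\rangle}$, where $\mu$ runs through a lattice $\Lambda\subset\mathfrak t$. Let $R_+$ be the set of positive roots, $\kappa$ their number, and $\rho$ their half sum. We identify $\widehat G$ with the set $\Lambda_+$ of dominant weights. Put
\[J=\prod_{\alpha\in R_+}(1-e^{-\alpha}).\]
The ramified covering $G/T\times T\to G$ has Jacobian $|J|^2$. For a class function $f$, Weyl's integration and character formulas read
\begin{equation}\label{weyl}
\|f\|_{L^p(G)}^p=\frac1{|W|}\int_T|Jf|^p|J|^{2-p},\qquad
J\chi_\lambda=\sum_{w\in W}\operatorname{sgn}(w)\,e^{w(\lambda+\rho)-\rho}.
\end{equation}
Thus $Jf$ is anti-symmetric up to the shift by $\rho$. For $\Omega\subseteq\mathfrak t$, define $\Pi_\Omega e^\mu=1_\Omega(\mu+\rho)e^\mu$. If $\Omega$ is $W$-invariant and $\Sigma=\{\lambda\in\Lambda_+:\lambda+\rho\in\Omega\}$, then
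\begin{equation}\label{transfer}
J\,S_\Sigma f=\Pi_\Omega(Jf).
\end{equation}

For $v\in\mathfrak t$, let $N(v)$ be the number of $\alpha\in R_+$ with $\langle\alpha,v\rangle\ne0$. The adjoint orbit of $v$ has dimension $2N(v)$. We write $m=2N+1$, so that $N=\min_{v\neq0}N(v)$ when $G$ is simple. Condition (3) of Theorem \ref{main} is equivalent to
\begin{equation}\label{range}
-1<N(2-p)<p-1.
\end{equation}

\subsection{Three estimates}
\begin{thm}\label{thmA}
There is an enumeration of $\widehat G$ whose initial segments $\Sigma$ satisfy $\|S_\Sigma\|_{L^p_{\cl}(G)}\lesssim1$ for each $p\in(\frac{2m}{m+1},\frac{2m}{m-1})$.
\end{thm}

\begin{thm}\label{thmB}
Let $G$ be simple, let $q=\frac{2m}{m+1}$, and let $K$ be sufficiently large. If a finite set $\Sigma\subset\Lambda_+$ contains all dominant weights with $|\lambda|\le K$, then
\[\|S_\Sigma\|_{L^q_{\cl}(G)}\gtrsim(\log K)^{1-1/q}.\]
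\end{thm}

\begin{thm}\label{thmC}
Let $G$ be simple and simply connected, let $p\ne2$, and let $\beta$ be a dominant element of the root lattice. For every $\varepsilon>0$ there is $L<\infty$ such that
\[|a(\lambda+\beta)-a(\lambda)|\le\varepsilon\,\|\mathcal M_a\|_{L^p(G)}\]
for all functions $a$ on $\Lambda_+$ and all $\lambda\in\Lambda_+$ with $|\lambda|\ge L$.
\end{thm}

We first deduce the results of the introduction. If $G'$ is a quotient of $G$, functions on $G'$ lift isometrically to $G$, and $\widehat{G'}\subseteq\widehat G$. Hence a convergent method on $G$ restricts to a convergent method on $G'$, both for class functions and for general functions.

\begin{proof}[Proof of Theorem \ref{main}]
The characters span a dense subspace of $L^p_{\cl}(G)$, so Theorem \ref{thmA} gives (3)$\Rightarrow$(1). By orthogonality, the coefficients of a convergent character series are the Fourier coefficients of its sum. Thus (1)$\Rightarrow$(2).

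Assume (2). Passing to a simple quotient with the same $m$, we may suppose that $G$ is simple. By the Banach--Steinhaus theorem, the $S_{\Sigma_j}$ are uniformly bounded on $L^p_{\cl}(G)$. This space is the $L^p$ space of the set of conjugacy classes, and the $S_{\Sigma_j}$ are orthogonal projections when $p=2$. If (3) failed, duality and interpolation would give a uniform bound on $L^q_{\cl}(G)$ for $q=\frac{2m}{m+1}$. This contradicts Theorem \ref{thmB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} and Corollary \ref{cor}]
Averaging over the kernel of the universal covering shows that $S_\Sigma$ has the same norm on the covering group. So let $G$ be simply connected, and suppose that $\|S_\Sigma\|_{L^p(G)}\le A$.

First let $G$ be simple, with root lattice $Q$. The congruence classes are the intersections of $\Lambda_+$ with the cosets of $Q$. The monoid $\Lambda_+\cap Q$ is finitely generated, and adding a dominant weight to a dominant weight does not decrease its length. Apply Theorem \ref{thmC} to each generator with $\varepsilon=1/(A+1)$. We get $L=L(G,p,A)$ such that
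\[1_\Sigma(\lambda+\beta)=1_\Sigma(\lambda)\qquad\text{for }|\lambda|\ge L,\quad\beta\in\Lambda_+\cap Q.\]
Let $\lambda,\lambda'$ be congruent and of length at least $L$, and put $\lambda''=\lambda+[\Lambda:Q]\lambda'$. Both $\lambda''-\lambda$ and $\lambda''-\lambda'$ belong to $\Lambda_+\cap Q$, so $1_\Sigma(\lambda)=1_\Sigma(\lambda')$.

Consequently $\Sigma$ is a union of cells of a finite partition that depends only on $G,p,A$. The cells are the single weights of length less than $L$, and the congruence classes with those weights removed. The projection onto a congruence class is convolution with a measure on the center. Hence the projection onto each cell is convolution with a measure.

Now let $G=G_1\times\dots\times G_r$ with simple factors. Test $S_\Sigma$ on the product of a function on $G_i$ with irreducible characters of the other factors. This shows that every slice of $\Sigma$ in $\widehat{G_i}$ has multiplier norm at most $A$. Therefore $1_\Sigma$ is constant on products of cells. There are finitely many such sets $\Sigma$, and each gives convolution with a measure. Since measures act boundedly on $L^p$, the theorem follows.

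For the corollary, pass to a simple quotient. A convergent method would give infinitely many sets $\Sigma$ with uniformly bounded $S_\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}
For a weight $u$ on the circle and $1<p<\infty$, set
\[[u]_{A_p}=\sup_I\Big(\frac1{|I|}\int_Iu\Big)\Big(\frac1{|I|}\int_Iu^{-\frac1{p-1}}\Big)^{p-1},\]
where $I$ runs over arcs.

\begin{thm}[Hunt--Muckenhoupt--Wheeden \cite{HMW}]\label{hmw}
If $[u]_{A_p}\le C$, then the Riesz projection is bounded on $L^p(u)$, with a bound depending only on $p$ and $C$.
\end{thm}

Call $v\in\mathfrak t$ \emph{integral} if $\langle\Lambda,v\rangle\subseteq\mathbb Z$. We claim no novelty for the next lemma. The method is that of \cite{Stanton}, and H\"older's inequality is used as in \cite[Section 3]{HW}.

\begin{lem}\label{half}
Assume \eqref{range}. Let $v$ be integral with $N(v)\le N$, and let $\Omega$ be $\{\eta:\langle\eta,v\rangle\le c\}$ or $\{\eta:\langle\eta,v\rangle<c\}$. Then $\Pi_\Omega$ is bounded on $L^p(T,|J|^{2-p})$, uniformly in $c$.
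\end{lem}
\begin{proof}
On each circle $\theta\mapsto x\exp(\theta v)$, the operator $\Pi_\Omega$ keeps the frequencies below a fixed integer. Up to modulation, it is the identity minus the Riesz projection. For almost every $x$, the restriction of $|J|^{2-p}$ to this circle is a positive constant times
\[\prod_{\alpha\in R_+,\ \langle\alpha,v\rangle\ne0}u_\alpha^{1/N(v)},\qquad
u_\alpha(\theta)=\big|1-e^\alpha(x)e^{i\theta\langle\alpha,v\rangle}\big|^{N(v)(2-p)}.\]
The product is empty if $N(v)=0$. Since $-1<N(v)(2-p)<p-1$, each $u_\alpha$ is an $A_p$ weight. Its constant does not depend on $x$, because changing $x$ only translates $u_\alpha$. By H\"older's inequality, the $A_p$ constant of the product is at most $\prod[u_\alpha]_{A_p}^{1/N(v)}$. Apply Theorem \ref{hmw} on each circle and integrate in $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For each simple ideal $\mathfrak g_i$, choose a nonzero $v\in\mathfrak t\cap\mathfrak g_i$ that minimizes $N(v)$. The roots orthogonal to $v$ cut out a nonzero rational subspace of $\mathfrak t\cap\mathfrak g_i$, so we may take $v$ integral. Its $W$-orbit spans $\mathfrak t\cap\mathfrak g_i$. Collect these orbits, an integral basis of the center of $\mathfrak g$, and the negatives of all these vectors. We obtain a $W$-invariant symmetric spanning set $\{v_1,\dots,v_k\}$ of integral vectors with $N(v_j)\le N$.

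For $\eta\in\mathfrak t$, let $u_1(\eta)\ge\dots\ge u_k(\eta)$ be the decreasing rearrangement of the numbers $\langle\eta,v_j\rangle$. The map $u=(u_1,\dots,u_k)$ is $W$-invariant, and $u_1$ is a norm. Order $\Lambda_+$ by the lexicographic order $\prec$ of $u(\lambda+\rho)$, breaking ties arbitrarily. Each weight has finitely many predecessors, so this is an enumeration.

Let $\Sigma$ be the initial segment ending at $\lambda_0$, and put $c=u(\lambda_0+\rho)$. Then \eqref{transfer} holds with
\[\Omega=\{\eta:u(\eta)\prec c\}\cup\bigcup_{\lambda\in\Sigma,\ u(\lambda+\rho)=c}W(\lambda+\rho).\]
Partition $\mathfrak t$ into at most $3^{k^2}$ cells according to the signs, in $\{-,0,+\}$, of the numbers $\langle\eta,v_j\rangle-c_i$. We have $u_i(\eta)>c_i$ exactly when at least $i$ of the numbers $\langle\eta,v_j\rangle$ exceed $c_i$, and similarly for $\ge$. So the sign of each $u_i-c_i$ is constant on a cell. On a cell where $u=c$, every $\langle\eta,v_j\rangle$ has a prescribed value, and the cell is a single point. Hence $\Omega$ is a union of cells.

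The multiplier of a cell is a product of at most $2k^2$ operators from Lemma \ref{half} or their complements. Thus $\Pi_\Omega$ is bounded on $L^p(T,|J|^{2-p})$ independently of $\lambda_0$. Now use \eqref{weyl} and \eqref{transfer}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}
In this section $G$ is simple, $q=\frac{2m}{m+1}=\frac{2N+1}{N+1}$, and $p=\frac q{q-1}$. Thus $1<q<2$ and
\begin{equation}\label{critical}
N(2-q)=q-1.
\end{equation}
We write $T$ additively, and $|x|$ is the distance from $x$ to $0$. For $\psi\in C_c^\infty(\mathfrak t)$, $L\ge1$, and any fixed $B$, Poisson summation gives
\begin{equation}\label{poisson}
\Big|\sum_{\mu\in\Lambda}\psi\Big(\frac{\mu+\rho}L\Big)e^\mu(x)\Big|\lesssim L^l(1+L|x|)^{-B}.
\end{equation}

\subsection{Removing part of the Jacobian}
Set
\[J_L=\prod_{\alpha\in R_+}\big(1+L|1-e^\alpha|\big).\]
The first lemma allows us to ignore the zeros of $J$.

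\begin{lem}\label{remez}
Fix $C_0$. If $F$ is a trigonometric polynomial on $T$ with frequencies in $\{|\mu|\le C_0L\}$, then
\[\int_T|F|^qJ_L^{2-q}\lesssim L^{\kappa(2-q)}\int_T|F|^q|J|^{2-q}.\]
\end{lem}
\begin{proof}
Put $u=J_L^{2-q}$. Then $u(x)\lesssim(1+L|x-y|)^\kappa u(y)$. The polynomial $F$ is reproduced by convolution with a kernel of the form in \eqref{poisson}. Taking $B=l+1+\kappa$ and using Jensen's inequality, we get
\begin{equation}\label{local}
|F(x)|^qu(x)\lesssim\int_T\frac{L^l}{(1+L|x-y|)^{l+1}}|F(y)|^qu(y)\,dy.
\end{equation}
Let $E$ be the set where $|1-e^\alpha|<\varepsilon/L$ for some root $\alpha$. It occupies a fraction $O(\varepsilon)$ of every ball of radius $1/L$. Integrating \eqref{local} over $E$ therefore gives $\int_E|F|^qu\lesssim\varepsilon\int_T|F|^qu$. Fix $\varepsilon$ so small that $E$ carries at most half of $\int_T|F|^qu$. Outside $E$ we have $J_L\lesssim L^\kappa|J|$, and the lemma follows.
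\end{proof}

Let $\Lambda'$ be the intersection of all lattices generated by $l$ linearly independent roots. It has finite index in $\Lambda$. Fix a basis $h_1,\dots,h_l$ of $\Lambda'$.

\begin{lem}\label{cluster}
For $1\le i\le l$ we have $J_L\gtrsim(L|1-e^{h_i}|)^N$ on $T$.
\end{lem}
\begin{proof}
Given $x$, let $r\geq0$ be the least number such that the roots with $|1-e^\alpha(x)|\le r$ span $\mathfrak t$. The roots with $|1-e^\alpha(x)|<r$ form the cluster. They are all orthogonal to some $v\ne0$, so at least $N(v)\geq N$ positive roots lie outside it. Keeping only their factors gives $J_L(x)\ge(Lr)^N$.

On the other hand, $h_i$ is an integer combination of $l$ independent roots with $|1-e^\alpha(x)|\le r$. The coefficients are bounded, since there are finitely many choices of these roots. Hence $|1-e^{h_i}(x)|\lesssim r$.
\end{proof}

\subsection{The boundary of an arbitrary set}
Choose $b\in\Lambda'$ so that the parallelepiped $P=b+\sum_i[0,1]h_i$ lies in the open dominant chamber. For an integer $L\geq1$, consider the cube
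\[\mathcal Q_L=\Big\{Lb+\sum_in_ih_i:\ n_i\in\{0,\dots,L-1\}\Big\}\subset\Lambda_+.\]

\begin{lem}\label{boundary}
Let $\Sigma$ and $K$ be as in Theorem \ref{thmB}. There are $L\gtrsim K$ and $h\in\{h_1,\dots,h_l\}$ such that
\[\sum_{r\ge1}\frac1{r^2}\,\#\big\{\lambda:\ \lambda,\lambda+rh\in\mathcal Q_L,\ 1_\Sigma(\lambda)\ne1_\Sigma(\lambda+rh)\big\}\gtrsim L^{l-1}\log L.\]
\end{lem}
\begin{proof}
Step 1. Let $\theta_L$ be the proportion of $\mathcal Q_L$ that lies in $\Sigma$. It equals $1$ for some $L$ comparable to $K$, and it tends to $0$ because $\Sigma$ is finite. The symmetric difference of $\mathcal Q_L$ and $\mathcal Q_{L+1}$ has $O(L^{l-1})$ points, so $|\theta_{L+1}-\theta_L|\lesssim1/L$. Hence there is $L\gtrsim K$ with $\theta_L\in[\frac13,\frac23]$.

Step 2. For a coordinate line $\ell$ of $\mathcal Q_L$, let $\theta(\ell)$ be the proportion of $\ell$ that lies in $\Sigma$. On a product space, the variance of a function is at most the sum of its mean variances in the separate coordinates (the Efron--Stein inequality). Therefore
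\[\frac29\le\theta_L(1-\theta_L)\le\sum_{i=1}^l\frac1{L^{l-1}}\sum_{\ell\parallel h_i}\theta(\ell)(1-\theta(\ell)).\]
So there are $c=c(l)\in(0,\frac12)$ and a direction $h=h_i$ in which at least $cL^{l-1}$ lines satisfy $\theta(\ell)\in[c,1-c]$.

Step 3. Identify such a line with $\{1,\dots,L\}$. Let $E$ be its part in $\Sigma$ and $E'$ the rest. Let $n$ be an integer with $2\le n\le cL/2$, and cut the line into intervals of $n$ points and a shorter remainder. One of these intervals contains at least $cn/2$ points of $E$, and one contains at least $cn/2$ points of $E'$. As a window of $n$ points slides from the first to the second, its number of points in $E$ changes by at most one at each step. Since $n-cn\ge1$, some window contains at least $cn/2$ points of each set.

Thus at least $c^2n^2/4$ pairs $(s,t)\in E\times E'$ satisfy $|s-t|<n$. Taking $n=2^j$, we obtain
\[\sum_{(s,t)\in E\times E'}\frac1{|s-t|^2}\ge\frac34\sum_{j\ge1}4^{-j}\,\#\{(s,t)\in E\times E':|s-t|<2^j\}\gtrsim\log L.\]
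Summing over the lines from Step 2 proves the lemma.
\end{proof}

\subsection{The test function}
Take $L$ and $h$ from Lemma \ref{boundary}, and let $A=\|S_\Sigma\|_{L^q_{\cl}(G)}$. Fix a smooth $\psi$ with compact support in the open dominant chamber and with $\psi=1$ near $P$. Set
\[f=\sum_{\lambda\in\Lambda_+}\psi\Big(\frac{\lambda+\rho}L\Big)\chi_\lambda,\qquad F=J\,S_\Sigma f.\]
By \eqref{weyl} and \eqref{poisson}, $|Jf(x)|\lesssim L^l(1+L|x|)^{-B}$. Since $|J(x)|\lesssim|x|^\kappa$ and $q<2$,
\[\int_T|F|^q|J|^{2-q}\le A^q\int_T|Jf|^q|J|^{2-q}\lesssim A^qL^{l(q-1)-\kappa(2-q)}.\]
Lemmas \ref{remez} and \ref{cluster}, together with \eqref{critical}, now give
\begin{equation}\label{upper}
\int_T|F|^q|1-e^h|^{q-1}\lesssim A^qL^{(l-1)(q-1)}.
\end{equation}

From $|1-e^{rh}|\le\min\{2,r|1-e^h|\}$ and $p>1$ we get
\[\sum_{r\ge1}r^{-2}|1-e^{rh}|^p\lesssim|1-e^h|.\]
We apply the Hausdorff--Young inequality, then Minkowski's inequality with $q\le p$, and finally \eqref{upper}, noting that $q/p=q-1$:
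\begin{align*}
\sum_{r\ge1}\frac1{r^2}\sum_{\mu\in\Lambda}|\widehat F(\mu+rh)-\widehat F(\mu)|^p
&\le\sum_{r\ge1}\frac1{r^2}\|(1-e^{rh})F\|_{L^q(T)}^p\\
&\le\bigg(\int_T|F|^q\Big(\sum_{r\ge1}\frac{|1-e^{rh}|^p}{r^2}\Big)^{q/p}\bigg)^{p/q}
\lesssim A^pL^{l-1}.
\end{align*}
For dominant $\lambda$, formula \eqref{weyl} shows that $\widehat F(\lambda)=\psi(\frac{\lambda+\rho}L)1_\Sigma(\lambda)$. Since $L$ is large, $\widehat F=1_\Sigma$ on $\mathcal Q_L$. By Lemma \ref{boundary}, the left side above is $\gtrsim L^{l-1}\log L$. Hence $A^p\gtrsim\log L\gtrsim\log K$, which proves Theorem \ref{thmB}. \qed

\section{Proof of Theorem \ref{thmC}}
The adjoint of $\mathcal M_a$ is $\mathcal M_{\bar a}$, so we may assume $1\le p<2$. If the theorem fails, there are $\varepsilon>0$, functions $a_j$, and dominant weights $\lambda_j$ with
\begin{equation}\label{contra}
\|\mathcal M_{a_j}\|_{L^p(G)}\le1,\qquad|\lambda_j|\to\infty,\qquad|a_j(\lambda_j+\beta)-a_j(\lambda_j)|\ge\varepsilon.
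\end{equation}
In particular $|a_j|\le1$.

Let $\omega_1,\dots,\omega_l$ be the fundamental weights, and write $\lambda_j=\sum_in_{ij}\omega_i$. After passing to a subsequence, there is a nonempty set $I$ such that $n_{ij}\to\infty$ for $i\in I$, while $n_{ij}$ is constant for $i\notin I$. Thus $\lambda_j=\nu_j+\mu_0$, where $\nu_j=\sum_{i\in I}n_{ij}\omega_i$ and $\mu_0$ is a fixed dominant weight.

Let $H$ be the centralizer in $G$ of $\{\omega_i:i\in I\}$. It is a proper connected subgroup containing $T$, and its simple roots are those with index outside $I$. We identify $\widehat H$ with the set of $H$-dominant weights. If $\mu\in\widehat H$, then $\nu_j+\mu\in\Lambda_+$ for large $j$. By a diagonal argument we may assume that
\[a(\mu)=\lim_{j\to\infty}a_j(\nu_j+\mu)\]
exists for every $\mu\in\widehat H$. Let $\mathcal B$ be the central multiplier on $L^2(H)$ with symbol $a$. We shall prove that $a(\mu_0+\beta)=a(\mu_0)$, contradicting \eqref{contra}.

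\subsection{Pull back from $G$ to $H$}
Let $V\neq0$ be the orthogonal complement in $\mathfrak g$ of the Lie algebra of $H$. It is invariant under $\Ad(H)$.

\begin{lem}\label{weights}
Let $\varphi_1,\dots,\varphi_r\in C_c(V)$ be nonnegative, let $Y_1,\dots,Y_r\in V$, and set
\begin{equation}\label{weight}
w(h)=\int_V\Big(\sum_{k}\varphi_k\big(X+\Ad(h)Y_k\big)\Big)^{p/2}dX.
\end{equation}
Then
\begin{equation}\label{weighted}
\int_H|\mathcal BF|^pw\le\int_H|F|^pw\qquad\text{for all }F\in L^2(H).
\end{equation}
\end{lem}
\begin{proof}
Since $w$ is bounded and $p<2$, it suffices to treat a trigonometric polynomial $F=\sum_\mu F_\mu$, where $F_\mu$ is a sum of matrix coefficients of $\mu\in\widehat H$.

Step 1. We extend $F$ to $G$. For $\nu\in\Lambda_+$, let $\xi_\nu$ be a unit highest weight vector of the representation $\pi_\nu$, and put
\[D_\nu(g)=\langle\pi_\nu(g)\xi_\nu,\xi_\nu\rangle.\]
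The vector $\xi_\nu\otimes\xi_{\nu'}$ generates a copy of $\pi_{\nu+\nu'}$, so $D_{\nu+\nu'}=D_\nu D_{\nu'}$. If $\nu$ is a combination of the $\omega_i$ with $i\in I$, then $H$ acts on $\xi_\nu$ by a character, namely $D_\nu|_H$.

Fix a multiple $\sigma$ of $\sum_{i\in I}\omega_i$ so large that $\sigma+\mu\in\Lambda_+$ for all $\mu$ occurring in $F$. The $H$-span $E_\mu$ of $\xi_{\sigma+\mu}$ is the irreducible $H$-module with highest weight $\sigma+\mu$. Hence $D_\sigma F_\mu$ is the restriction to $H$ of a sum $f_\mu$ of functions $\langle\pi_{\sigma+\mu}(g)\xi,\xi'\rangle$ with $\xi,\xi'\in E_\mu$.

For large $j$, put $\tau_j=\nu_j-\sigma\in\Lambda_+$. The space $\xi_{\tau_j}\otimes E_\mu$ is the $H$-span of $\xi_{\tau_j}\otimes\xi_{\sigma+\mu}$, so it lies in a copy of $\pi_{\nu_j+\mu}$. Therefore $D_{\tau_j}f_\mu$ is a sum of matrix coefficients of $\pi_{\nu_j+\mu}$. This gives the exact identity
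\begin{equation}\label{exact}
\mathcal M_{a_j}(D_{\tau_j}f)=D_{\tau_j}f^{(j)},\qquad f=\sum_\mu f_\mu,\quad f^{(j)}=\sum_\mu a_j(\nu_j+\mu)f_\mu.
\end{equation}
The functions $f^{(j)}$ converge uniformly on $G$ to some $f^{(\infty)}$. On $H$ we have $|f|=|F|$ and $|f^{(\infty)}|=|\mathcal BF|$.

Step 2. By Schur orthogonality, $d\gamma_j=d_{\tau_j}|D_{\tau_j}|^2dg$ is a probability measure, and
\[\int_G|D_{\omega_i}|^2d\gamma_j=\frac{d_{\tau_j}}{d_{\tau_j+\omega_i}}=\prod_{\alpha\in R_+}\frac{\langle\tau_j+\rho,\alpha\rangle}{\langle\tau_j+\rho+\omega_i,\alpha\rangle}.\]
For $i\in I$ this tends to $1$, because $\langle\tau_j,\alpha\rangle\to\infty$ whenever $\langle\omega_i,\alpha\rangle>0$. Now $|D_{\omega_i}|\le1$, with equality exactly on the stabilizer of the line $\mathbb C\xi_{\omega_i}$, which is the centralizer of $\omega_i$. So every weak limit point of $(\gamma_j)$ is supported on $H$. Each $\gamma_j$ is invariant under translation by $H$. Hence $\gamma_j$ converges weakly to the Haar probability measure of $H$.

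Step 3. Let $\phi_1,\dots,\phi_r\in C(G)$ be nonnegative and let $y_1,\dots,y_r\in G$. By the Marcinkiewicz--Zygmund theorem, a contraction on $L^p$ remains a contraction on $L^p$ functions with values in a Hilbert space. Apply this to $\mathcal M_{a_j}$ and to
\[g\longmapsto\Big(x\mapsto d_{\tau_j}^{1/2}\,(D_{\tau_j}f)(x^{-1}gy_k)\Big)_{k}\in\bigoplus_kL^2(G,\phi_k\,dx).\]
The squared norm of this vector is $\sum_k\int\phi_k(gy_kx^{-1})|f(x)|^2d\gamma_j(x)$. Since $\mathcal M_{a_j}$ commutes with left and right translations, \eqref{exact} shows that its effect is to replace $f$ by $f^{(j)}$. Let $j\to\infty$. Step 2 and dominated convergence give
\begin{equation}\label{square}
\int_G\mathcal S(\mathcal BF)^{p/2}\le\int_G\mathcal S(F)^{p/2},\qquad
\mathcal S(F)(g)=\sum_k\int_H\phi_k(gy_kx^{-1})|F(x)|^2dx.
\end{equation}

Step 4. For small $X\in V$, the map $(X,h)\mapsto\exp(X)h$ gives coordinates on a neighborhood of $H$. In them Haar measure is $c(X)\,dX\,dh$, with $c$ continuous and positive. Let $\zeta_\delta\geq0$ be continuous functions on $H$ with integral $1$ whose supports shrink to the identity. For small $\delta>0$, choose
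\[\phi_k(\exp(X)h)=\varphi_k(X/\delta)\,\zeta_\delta(h),\qquad y_k=\exp(\delta Y_k),\]
with $\phi_k=0$ outside the coordinate neighborhood. Then $\mathcal S(F)$ is supported on points $g=\exp(\delta X)h$ with $X$ in a fixed compact set. For these points,
\[gy_k=\exp(\delta X)\exp(\delta\Ad(h)Y_k)\,h=\exp(\delta X')\,h'h,\]
where $X'\in V$, $h'\in H$, and $X'\to X+\Ad(h)Y_k$ and $h'\to e$ uniformly as $\delta\to0$. It follows that
\[\mathcal S(F)(\exp(\delta X)h)\longrightarrow|F(h)|^2\sum_k\varphi_k\big(X+\Ad(h)Y_k\big)\]
uniformly, and likewise for $\mathcal BF$. Divide \eqref{square} by $c(0)\delta^{\dim V}$ and let $\delta\to0$ to obtain \eqref{weighted}.
\end{proof}

\begin{rmk}
The following observation is not needed for the proof, but it explains \eqref{weight}. Take $H=T$ and $\varphi_k=\varphi(\cdot-Y_k)$, which corresponds to tori through one common point, and let the $Y_k$ fill a large ball evenly. After normalization, $w$ approaches
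\[|\det(\Ad(h)-1)|_V|^{1-p/2}=|J(h)|^{2-p}.\]
So \eqref{weight} generalizes the Jacobian weight, and it leaves us free to choose where the translates meet.
\end{rmk}

\subsection{Besicovitch weights}
For $Y\in V$ and a unit vector $U\in V$, put
\[s(h)=\langle\Ad(h)Y,U\rangle.\]

\begin{lem}\label{commute}
The operator $\mathcal B$ commutes with multiplication by $s$.
\end{lem}
\begin{proof}
Let $\varphi\in C_c(\mathbb R)$ and $\vartheta\in C_c(U^\perp)$ be nonnegative and nonzero, where $U^\perp$ is taken in $V$. Let $b_k,c_k\in\mathbb R$. In Lemma \ref{weights}, choose
\[Y_k=b_kY,\qquad\varphi_k(zU+X')=\varphi(z+c_k)\,\vartheta(X'/R)\quad(X'\in U^\perp).\]
Divide by $R^{\dim V-1}$ and let $R\to\infty$. We find that \eqref{weighted} holds for
\begin{equation}\label{scalar}
w(h)=\int_{\mathbb R}\Big(\sum_k\varphi\big(z+c_k+b_ks(h)\big)\Big)^{p/2}dz.
\end{equation}

Fix $s_0\in\mathbb R$, and set $t=(s-s_0)/C$ with $C>0$ so large that $|t|\le1$ on $H$. Fix $0<\eta<1$, and let $\varphi$ be supported in $[-\eta,\eta]$. We use a standard family of lines from the construction of Besicovitch sets (see \cite{Keich}). For $\epsilon\in\{0,1\}^n$, put
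\[\ell_\epsilon(t)=\sum_{i=1}^n\epsilon_i2^i\Big(t-\frac in\Big),\qquad
w_n(t)=2^{-n}\int_{\mathbb R}\Big(\sum_\epsilon\varphi\big(z+\ell_\epsilon(t)\big)\Big)^{p/2}dz.\]
Up to a constant factor, $w_n(t(h))$ has the form \eqref{scalar}.

Suppose that $t\le-\eta$. The numbers $x_i=2^i(\frac in-t)$ satisfy $x_1\ge2\eta$ and $x_{i+1}\ge2x_i$. By induction, $x_k-\sum_{i<k}x_i\ge2\eta$. Hence the points $\ell_\epsilon(t)$ are $2\eta$-separated, and
\begin{equation}\label{large}
w_n(t)=\int_{\mathbb R}\varphi^{p/2}>0.
\end{equation}

Suppose that $\eta\le t\le1$, and let $k=\lceil nt\rceil$. The terms with $i\le k$ contribute at most
\[\sum_{i\le k}2^i\,\frac{k-i+1}n\le\frac{2^{k+2}}n\]
to $|\ell_\epsilon(t)|$, and the sum of the other terms takes at most $2^{n-k}$ values. So the integrand defining $w_n(t)$ is supported on a set of measure at most
\[2^{n-k}\Big(\frac{2^{k+3}}n+2\Big)\le2^n\Big(\frac8n+2^{1-n\eta}\Big).\]
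Since $p<2$, H\"older's inequality yields
\begin{equation}\label{small}
w_n(t)\le\Big(\int_{\mathbb R}\varphi\Big)^{p/2}\Big(\frac8n+2^{1-n\eta}\Big)^{1-p/2}\longrightarrow0.
\end{equation}

Let $F\in L^2(H)$ vanish outside $\{t\ge\eta\}$. By \eqref{weighted}, \eqref{large}, and \eqref{small}, $\mathcal BF=0$ almost everywhere on $\{t\le-\eta\}$. Letting $\eta\to0$, and then repeating the argument with $-t$ in place of $t$, we get
\[1_{\{s<s_0\}}\,\mathcal B\,1_{\{s>s_0\}}=0=1_{\{s>s_0\}}\,\mathcal B\,1_{\{s<s_0\}}.\]
For all but countably many $s_0$ the set $\{s=s_0\}$ is null, and then $\mathcal B$ commutes with $1_{\{s>s_0\}}$. The function $s$ is a uniform limit of linear combinations of these indicators, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $Z$ be the center of $G$. The subalgebra generated by $V$ is normalized by $V$ and by the Lie algebra of $H$. It is therefore a nonzero ideal, and so equals $\mathfrak g$. Thus an element of $H$ acts trivially on $V$ only if it lies in $Z$. The real functions $s$, for varying $Y$ and $U$, consequently separate the points of $H/Z$. By Lemma \ref{commute} and the Stone--Weierstrass theorem, $\mathcal B$ commutes with multiplication by every continuous function on $H/Z$.

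Let $\chi$ and $\chi'$ be the irreducible characters of $H$ with highest weights $\mu_0$ and $\mu_0+\beta$. Since $\beta$ lies in the root lattice, $e^\beta=1$ on $Z$, and $\phi=\chi'\overline\chi$ is a function on $H/Z$. Hence
\[a(\mu_0+\beta)\langle\phi\chi,\chi'\rangle=\langle\mathcal B(\phi\chi),\chi'\rangle=\langle\phi\,\mathcal B\chi,\chi'\rangle=a(\mu_0)\langle\phi\chi,\chi'\rangle.\]
As $\langle\phi\chi,\chi'\rangle=\int_H|\chi\chi'|^2>0$, we conclude that $a(\mu_0+\beta)=a(\mu_0)$. This contradicts \eqref{contra}.
\end{proof}

\section{Some remarks}
\paragraph{1} The conjugacy classes of $U(n)$, $n\geq2$, form the distinguished boundary of the symmetrized polydisc, and $m=2n-1$. By Theorem \ref{main}, the Laurent Schur polynomials can be ordered into a Schauder basis of the symmetric functions in $L^p(\mathbb T^n,\prod_{j<k}|z_j-z_k|^2)$ exactly when
\[\frac{2n-1}n<p<\frac{2n-1}{n-1}.\]
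The upper bound says $(n-1)(p-2)<1$, whereas the one in \cite{HW} says $(n-1)(p-2)<2$. In both cases one variable meets a cluster of $n-1$ others. It moves on a circle here and in a disc there.
\vskip 10pt
\paragraph{2} Theorem \ref{main2} implies that $\|S_\Sigma\|_{L^p(G)}\to\infty$ as the cardinality of a finite set $\Sigma$ tends to infinity, for semisimple $G$ and every $p\ne2$. Our compactness argument gives no rate. For large $p$, a power of the cardinality is a lower bound by \cite{GST79}. For $p$ near $2$ we expect a power of its logarithm, but we have not proved this. We also do not claim that the exponent in Theorem \ref{thmB} is optimal.
\vskip 10pt
\paragraph{3} One can ask for a classification of the invariant projections on $L^p$ of other compact homogeneous spaces. Some hypothesis is needed for an analogue of Theorem \ref{main2}. For example, the Szeg\H o projection on $S^{2n-1}=SU(n)/SU(n-1)$ is invariant and bounded for $1<p<\infty$, but it is unbounded on $L^1$.

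\end{document}
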